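\documentclass[10pt]{article}
\usepackage[margin=1.2in]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{remark}{Remark}[section]
\newcommand{\E}{\mathbb{E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\HS}{\mathrm{HS}}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\artanh}{artanh}

\begin{document}

\title{Mean, covariance and free energy of high temperature spin models via martingale embedding}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\noindent{\bf Abstract:}
We prove that the adaptive Thouless--Anderson--Palmer (TAP) equations of Opper and Winther describe every Ising model satisfying the spectral high temperature condition, up to an error that can be read off from their solution. The interaction matrix is deterministic and the external field is arbitrary. The error in the free energy is bounded by the sum of the cubes of the predicted pair correlations, suitably normalized. The squared errors in the mean vector and the covariance matrix are bounded by the sum of their fourth powers. The proof uses a stochastic localization along which these correlations contract. We give three applications: a central limit theorem with explicit mean and variance, TAP estimates for orthogonally invariant spin glasses that hold for all external fields at once, and deterministic orthogonal interactions.

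\section{Introduction and main result}

Consider $n$ spins $X=(X_1,\dots,X_n)^\top$ with the Ising law
\begin{equation}\label{eq:ising}
P(X=x)=\frac1Z\exp\Big(\frac12x^\top Ax+h^\top x\Big),\qquad x\in\{-1,1\}^n,
\end{equation}
where $A$ is symmetric and $h\in\R^n$. Our standing assumption is that, for some $\delta\in(0,1)$,
\begin{equation}\label{eq:spec}
0\preceq A\preceq(1-\delta)I.
\end{equation}
The diagonal of $A$ affects only $Z$, so \eqref{eq:spec} covers every matrix whose extreme eigenvalues differ by at most $1-\delta$. Under \eqref{eq:spec}, Eldan, Koehler and Zeitouni \cite{EKZ} showed that for every $h$ and every $f$,
\begin{equation}\label{eq:PI}
\Var f(X)\le\frac1{4\delta}\sum_{i=1}^n\E\big(f(X^{\{i,+\}})-f(X^{\{i,-\}})\big)^2,
\end{equation}
where $X^{\{i,\pm\}}$ is $X$ with its $i$th coordinate set to $\pm1$. See also \cite{BB}.

Fang, Xie and Zhao \cite{FXZ} combined \eqref{eq:PI} with the martingale embedding of \cite{EMZ} to obtain central limit theorems (CLTs) for $\theta^\top X$. Berry--Esseen bounds in particular high temperature settings have since appeared in \cite{GP,LSXX}. The approximating Gaussian in \cite{FXZ} has the mean and variance of $\theta^\top X$. These are not identified there, and are left to be found one model at a time.

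We ask whether a single formula gives $\E X$, $\Cov(X)$ and $\log Z$ throughout \eqref{eq:spec}. Apart from expansions for lattice models, rigorous answers are known in three situations.
(a) If $\sum_{i\ne j}A_{ij}^2=o(n)$, the naive mean-field approximation gives $\log Z$ to leading order \cite{BM,JKM,El20}. Under stronger conditions it also gives the centering in the CLT \cite{DM,LDM}. This excludes spin glasses.
(b) If $A$ is drawn from a suitable ensemble, a reaction term specific to that ensemble corrects the naive approximation. For the Sherrington--Kirkpatrick (SK) model this is the TAP term \cite{TAP,Tal,Cha,Bol,ABSY}. For orthogonally invariant ensembles, see \cite{BS,FW,FLS}.
(c) Universality transfers limit theorems from invariant ensembles to sequences of matrices that imitate them \cite{DLS}. In particular, \cite{FMWW} obtains the limiting free energy of such sequences, and of the invariant ensembles, in the range \eqref{eq:spec}.

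A formula meant for an individual matrix was proposed by Opper and Winther \cite{OW01}, extending Parisi and Potters \cite{PP}. For $m\in(-1,1)^n$ write $v_i=1-m_i^2$. The \emph{adaptive TAP equations} ask for $m$ and a diagonal matrix $\Lambda\succ A$ such that
\begin{equation}\label{eq:TAP}
\chi:=(\Lambda-A)^{-1}\ \text{ has }\ \chi_{ii}=v_i,\qquad
m_i=\tanh\big(h_i+(Am)_i-\omega_im_i\big),\qquad \omega_i:=\Lambda_i-\frac1{v_i}.
\end{equation}
They are also the fixed point equations of expectation propagation \cite{Min,OW05}. The associated functional is
\begin{equation}\label{eq:F}
\cF(m)=\frac12m^\top Am+h^\top m+\sum_{i=1}^ns(m_i)
+\frac12\min_{\Lambda\succ A}\Big\{\sum_{i=1}^n(\Lambda_iv_i-\log v_i-1)-\log\det(\Lambda-A)\Big\},
\end{equation}
where $s(u)=-\frac{1+u}2\log\frac{1+u}2-\frac{1-u}2\log\frac{1-u}2$. The prediction is that $\E X\approx m$, $\Cov(X)\approx\chi$ and $\log Z\approx\Phi:=\sup\cF$. The derivation in \cite{OW01} assumes that the cavity fields are Gaussian, and further support comes from formal expansions \cite{OPW,MFC}. To our knowledge, no error bound for a given $(A,h)$ has been available that is useful at the scale of spin glasses.

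Given a solution of \eqref{eq:TAP}, define
\begin{equation}\label{eq:Gamma}
K_{ij}=\frac{\chi_{ij}}{v_iv_j}\quad(i\ne j),\qquad K_{ii}=0,\qquad \Gamma_p=\sum_{i\ne j}|K_{ij}|^p.
\end{equation}
We write $|\cdot|$, $\|\cdot\|$ and $\|\cdot\|_{\HS}$ for the Euclidean, operator and Hilbert--Schmidt norms.

\begin{theorem}\label{thm:main}
Assume \eqref{eq:spec} and let $h\in\R^n$. Then $\cF$ is strictly concave, \eqref{eq:TAP} has exactly one solution, and its $m$ maximizes $\cF$. Moreover,
\begin{align}
|\log Z-\Phi|&\le C\,\Gamma_3,\label{eq:main1}\\
|\E X-m|^2&\le C\,\Gamma_4,\label{eq:main2}\\
\|\Cov(X)-\chi\|_{\HS}^2&\le C\,\Gamma_4,\label{eq:main3}
\end{align}
where $C$ depends only on $\delta$.
\end{theorem}

The right-hand sides involve only the solution of \eqref{eq:TAP} at the given field, so a concave maximization produces both the approximation and a bound on its error. If $|K_{ij}|=O(n^{-1/2})$, the scale of a mean-field spin glass, then $\Gamma_3=O(\sqrt n)$ and $\Gamma_4=O(1)$. In that case, in root mean square, the magnetizations are accurate to $O(n^{-1/2})$ and the covariances to $O(n^{-1})$.

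Adding a diagonal matrix to $A$ adds the same matrix to $\Lambda$ and the same constant to $\log Z$ and $\Phi$. It leaves $m$, $\chi$ and $K$ unchanged. We use this without further comment.

\begin{remark}[The exponents]
For two spins with $A_{12}=a\to0$, a Taylor expansion gives $K_{12}=a+O(a^3)$ and
\[
\log Z-\Phi=\tfrac23a^3m_1m_2v_1v_2+O(a^4),\qquad
\Cov(X_1,X_2)-\chi_{12}=2a^2m_1m_2v_1v_2+O(a^3).
\]
Direct sums of such pairs show that \eqref{eq:main1} and \eqref{eq:main3} are sharp up to the constant. The cubic term is the leading term of the formal expansion in \cite{OPW}.
\end{remark}

\subsection{Application 1: A CLT with explicit mean and variance}

Let $A^\circ$ be $A$ with its diagonal set to zero, and let $\alpha=\max_i\sum_{j\ne i}A_{ij}^2$.

\begin{corollary}\label{cor:clt}
Assume \eqref{eq:spec}. For every unit vector $\theta$ and every $\tau\in\R$,
\begin{equation}\label{eq:mgf}
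\Big|\log\E e^{\tau\theta^\top X}-\tau\theta^\top m-\frac{\tau^2}2\theta^\top\chi\theta\Big|\le Ce^{C|\tau|}\big(\sqrt{\Gamma_4}+\|\chi\theta\|_\infty\big).
\end{equation}
Along any sequence of models with fixed $\delta$, $\Gamma_4\to0$ and $\|\chi\theta\|_\infty\to0$, the $2$-Wasserstein distance between the law of $\theta^\top X$ and $N(\theta^\top m,\theta^\top\chi\theta)$ therefore tends to $0$. Moreover, for every $h$,
\begin{equation}\label{eq:apriori}
\Gamma_4\le C\Big(\sum_{i\ne j}A_{ij}^4+\alpha^2\tr(A^\circ)^4\Big)\le C'n\alpha^2.
\end{equation}
The constants depend only on $\delta$.
\end{corollary}

The closest result is that of Lee, Deb and Mukherjee \cite{LDM}, whose temperature condition is not comparable with \eqref{eq:spec}. They center at the naive mean-field solution, take $\theta$ to be an approximate eigenvector of $A$, and require $n\alpha^2\to0$. They also observe that the last condition is necessary for their centering. The TAP centering goes past it.

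For example, let $A^\circ$ be $\beta/d$ times the adjacency matrix of any $d$-regular graph, with $|\beta|<1/2$. Then \eqref{eq:apriori} gives $\Gamma_4\le Cn/d^3$. Since $\chi^{-1}$ has diagonal entries at least $1$, we also have $\|\chi\theta\|_\infty\le2\|\theta\|_\infty$. Thus the CLT holds with explicit parameters for every field and every delocalized $\theta$ once $d\gg n^{1/3}$, whereas $n\alpha^2\to0$ requires $d\gg n^{1/2}$.

\subsection{Application 2: Invariant spin glasses in all external fields}

\begin{corollary}\label{cor:haar}
Let $A=O^\top\diag(\lambda_1,\dots,\lambda_n)O$, where $O$ is a Haar orthogonal matrix and $0\le\lambda_i\le\eta\le1-\delta$. With probability at least $1-e^{-n}$, simultaneously for all $h\in\R^n$, we have $\Gamma_4\le C\eta^4$ and
\[
|\log Z-\Phi|\le C\eta^3\sqrt n,\qquad |\E X-m|+\|\Cov(X)-\chi\|_{\HS}\le C\eta^2.
\]
Here $\E$ and $\Cov$ refer to \eqref{eq:ising} given $A$, and $C$ depends only on $\delta$.
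\end{corollary}

By conditioning on the eigenvalues, this covers the SK model with $\beta<1/4$. It also covers the Hopfield model $A=\beta\,\Xi^\top\Xi/N$, where $\Xi$ is an $N\times n$ standard Gaussian matrix with $n\le N$, when $4|\beta|\sqrt{n/N}$ stays below $1$ by a fixed margin. The field may depend on the disorder in any way, as it does in the posterior of a linear regression.

If $n=o(N)$ in the Hopfield model, then $\eta\to0$. Since $\|\chi\theta\|_\infty\le\|\theta\|_\infty+C\eta$ by \eqref{eq:G} below, Corollary~\ref{cor:clt} applies to every delocalized $\theta$. The condition $n\alpha^2\to0$ would require $n=o(N^{2/3})$.

\subsection{Application 3: Deterministic orthogonal interactions}

Marinari, Parisi and Ritort \cite{MPR} predicted that the sine model, with $J_{ij}=\frac2{\sqrt{2n+1}}\sin\frac{2\pi ij}{2n+1}$, has the same high temperature free energy as a model with a random orthogonal interaction. Limit statements of this kind belong to situation (c) above. Theorem~\ref{thm:main} gives a direct proof with a rate, and it also gives the correlations.

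\begin{corollary}\label{cor:orth}
Let $J$ be symmetric with $J^2=I$ and $\max_{i,j}|J_{ij}|\le L/\sqrt n$. Let $A=\beta J$ with $0<\beta<1/2$, let $h=0$, and put $\lambda=(1+\sqrt{1+4\beta^2})/2$. Then
\[
\Big|\frac{\log Z}n-\log2-\frac{\lambda-1}2+\frac{\log\lambda}4\Big|\le\frac C{\sqrt n},
\qquad
\Big\|\Cov(X)-I-\frac\beta\lambda J\Big\|_{\HS}\le C,
\]
where $C$ depends only on $\beta$ and $L$.
\end{corollary}

\subsection{Further remarks}

\begin{remark}[On the role of the external field]
The bound of \cite{FXZ} contains a supremum over all fields, because the martingale embedding moves the field. Ours moves it too, but Lemma~\ref{lem:contract} controls $\Gamma_p$ along the whole trajectory by its initial value. This is what makes Corollary~\ref{cor:orth} possible. For a Walsh--Hadamard matrix $J$ and a diagonal matrix $D$ with entries in $[0,1]$, the product $JDJ$ can have $n$ off-diagonal entries of order one, so an argument uniform over diagonal matrices would give nothing.
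\end{remark}

\begin{remark}[On the case $\Gamma_4\asymp1$]
For the SK model at fixed $\beta$, Theorem~\ref{thm:main} determines the mean and variance of a prescribed $\theta^\top X$ only up to $O(1)$, and Corollary~\ref{cor:clt} does not give a CLT. It does determine both to within $\epsilon$ for all but $O(\epsilon^{-2})$ of the vectors $\theta$ in any orthonormal basis. We make no claim outside \eqref{eq:spec}.
\end{remark}

\section{Proof of Theorem \ref{thm:main}}

The method is a form of Eldan's stochastic localization \cite{El13}. Using it to switch off the interaction goes back to \cite{EKZ}, and the freedom to choose the driving matrix is exploited in \cite{AKV}. Replacing the true mean in the drift by a TAP solution is the basis of the SK samplers in \cite{EMS,DLSS}. The main new ingredient is the driving matrix \eqref{eq:Q}.

\textbf{Proof outline.} In Step 1, we show that $\cF$ is concave. In Step 2, we bound the first derivatives of the TAP solution. In Step 3, we show that $\Phi$ nearly solves the differential equations that $\log Z$ solves exactly. In Step 4, we run a localization that sends $A$ to $0$, where the TAP approximation is exact, and we prove that $\Gamma_3$ and $\Gamma_4$ decay along it. In Step 5, we integrate the errors backward in time, using \eqref{eq:PI}.

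We write $a\lesssim b$ if $a\le Cb$ with $C$ depending only on $\delta$. A matrix is \emph{bounded} if its operator norm is $\lesssim1$. Let $M=\diag(m)$ and $V=\diag(v)$, and let $\circ$ denote the entrywise product.

\medskip
\textbf{Step 1: Concavity.}
Put $c=1-\delta$ and fix any $m\in(-1,1)^n$. The expression in braces in \eqref{eq:F} has Hessian $\chi\circ\chi\succ0$ in $\Lambda$. It tends to $+\infty$ at infinity and at the boundary of $\{\Lambda\succ A\}$. Hence it has a unique minimizer, which is smooth in $(A,m)$ and is characterized by $\chi_{ii}=v_i$.

Since $A\succeq0$, we have $\chi\succeq\Lambda^{-1}$, and so $\Lambda_i\ge1/v_i\ge1$. Together with $A\preceq cI$, this gives
\begin{equation}\label{eq:sandwich}
\Lambda^{-1}\preceq\chi\preceq(\Lambda-cI)^{-1},\qquad 0\le\omega_i\le c.
\end{equation}
Differentiating $\chi_{ii}=v_i$ gives $\partial\Lambda/\partial v=-(\chi\circ\chi)^{-1}$. Therefore
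\begin{equation}\label{eq:grad}
\partial_i\cF=h_i+(Am)_i-\artanh m_i-\omega_im_i,
\qquad -(\partial_i\partial_j\cF)=\chi^{-1}-N,
\end{equation}
where
\[
N=2MTM,\qquad T=\frac{\partial\omega}{\partial v}=V^{-2}-(\chi\circ\chi)^{-1}.
\]

\begin{lemma}\label{lem:concave}
We have $N\preceq\frac23\chi^{-1}$.
\end{lemma}

\begin{proof}
Put $y_i=1/v_i\ge1$, so that $\Lambda_i=y_i+\omega_i$. By \eqref{eq:sandwich} and the Schur product theorem,
$(\chi-\Lambda^{-1})\circ((\Lambda-cI)^{-1}-\chi)\succeq0$. Expanding the product,
\[
\chi\circ\chi\preceq\diag\Big(\frac{y_i+2\omega_i-c}{y_i(y_i+\omega_i)(y_i+\omega_i-c)}\Big),
\qquad\text{hence}\qquad
T\preceq\diag\Big(\frac{y_i\omega_i(c-\omega_i)}{y_i+2\omega_i-c}\Big).
\]
Now $m_i^2y_i=y_i-1$ and $0\le c-\omega_i\le1$. Also,
\[
(y_i+\omega_i-c)(y_i+2\omega_i-c)\ge(y_i-1+\omega_i)(y_i-1+2\omega_i)\ge3(y_i-1)\omega_i.
\]
It follows that $N\preceq\frac23\diag(y_i+\omega_i-c)=\frac23(\Lambda-cI)\preceq\frac23(\Lambda-A)$.
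\end{proof}

Thus $\cF$ is strictly concave. Since $\omega$ is bounded, $\partial_i\cF\to\mp\infty$ as $m_i\to\pm1$, uniformly in the other coordinates. So $\cF$ has a unique critical point, which is its maximizer. By \eqref{eq:grad}, critical points are the same as solutions of \eqref{eq:TAP}.

From now on all quantities are evaluated at this solution. By the implicit function theorem they are smooth in $(A,h)$. Let $\nabla$ be the gradient in $h$, and let $\partial_A\varphi[\dot A]$ be the derivative of $\varphi$ in the symmetric direction $\dot A$. The envelope theorem and Lemma~\ref{lem:concave} give
\begin{equation}\label{eq:env}
\nabla\Phi=m,\qquad
\partial_A\Phi[\dot A]=\tfrac12\tr\big(\dot A(\chi+mm^\top)\big),\qquad
H:=\nabla^2\Phi=(\chi^{-1}-N)^{-1}\preceq3\chi.
\end{equation}

\medskip
\textbf{Step 2: First derivatives.}
The entries of $\Lambda$ and $V^{-1}$ can be arbitrarily large, so we change variables. Let
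\[
D=\Lambda^{-1},\qquad q_i=1+\omega_iv_i\in[1,2],\qquad G=A(I-DA)^{-1}.
\]
Then $D_i=v_i/q_i\in(0,1]$ and $\|(I-DA)^{-1}\|\le1/\delta$. The matrix $G$ is symmetric, and
\begin{equation}\label{eq:G}
\begin{gathered}
\chi=(I-DA)^{-1}D=D+DGD,\qquad G=A+A\chi A,\qquad \|G\|\le\|A\|/\delta,\\
I+A\chi=\Lambda\chi=(I-AD)^{-1},\qquad K_{ij}=\frac{G_{ij}}{q_iq_j}\quad(i\ne j).
\end{gathered}
\end{equation}
In particular $\chi$, $H$, $G$ and $V^{-1}\chi$ are bounded. Also $|K_{ij}|\lesssim1$, so $\Gamma_4\lesssim\Gamma_3$.

Let $S=K\circ K$. Its row sums are at most $\|G\|^2$, so it is bounded, and $\|S\|_{\HS}^2=\Gamma_4$. We have $\chi\circ\chi=V(I+VSV)V$ and $\chi\circ\chi\succeq D\circ\chi=DV$. Hence $I+VSV\succeq\frac12I$, and the matrix
\[
R=(I+V^2S)^{-1}=I-V(I+VSV)^{-1}VS
\]
is bounded. Direct multiplication gives
\begin{equation}\label{eq:T}
(\chi\circ\chi)^{-1}=R^\top V^{-2},\qquad T=SR,\qquad R=I-V^2T,\qquad H=\chi+\chi NH.
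\end{equation}
So $T$ and $N$ are bounded, and
\begin{equation}\label{eq:small}
\|T\|_{\HS}+\|N\|_{\HS}+\|H-\chi\|_{\HS}\lesssim\sqrt{\Gamma_4}.
\end{equation}

Suppose now that $(A,h)$ moves with velocity $(\dot A,\dot h)$, and denote derivatives by dots. Put
\begin{equation}\label{eq:eps}
b=\dot h+\dot Am,\qquad\varepsilon=|b|+\|\dot A\|_{\HS}.
\end{equation}

\begin{lemma}\label{lem:lip}
The vectors $\dot m,\dot v,\dot\omega$ have Euclidean norm $\lesssim\varepsilon$. The matrices $\dot D,\dot\chi,\dot G,\dot K,\dot S,\dot T,\dot N,\dot H$ have Hilbert--Schmidt norm $\lesssim\varepsilon$. If $\dot A=0$, then $\dot m=H\dot h$, $\dot\omega=-2TM\dot m$ and $\dot G=G\dot DG$.
\end{lemma}

\begin{proof}
Differentiating $\chi_{ii}=v_i$ gives $\dot v=z-(\chi\circ\chi)\dot\Lambda$, where $z_i=(\chi\dot A\chi)_{ii}$ and $\dot\Lambda$ is viewed as a vector. By \eqref{eq:T},
\[
\dot\omega=T\dot v+r=-2TM\dot m+r,\qquad r=R^\top V^{-2}z.
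\]
The vector $V^{-2}z$ is the diagonal of $(V^{-1}\chi)\dot A(V^{-1}\chi)^\top$, so $|r|\lesssim\|\dot A\|_{\HS}$. Differentiating the equation for $m$ in \eqref{eq:TAP} gives $\chi^{-1}\dot m=b-M\dot\omega$, that is, $\dot m=H(b-Mr)$. This bounds $\dot m$, $\dot v$ and $\dot\omega$.

The numbers $D_i$ and $1/q_i$ are Lipschitz functions of $(v_i,\omega_i)\in[0,1]^2$. The bounds on $\dot D,\dot\chi,\dot G,\dot K,\dot S$ now follow from \eqref{eq:G} and the product rule. For the remaining matrices, use
\begin{equation}\label{eq:Tdot}
\dot T=R^\top\dot SR-2TV\dot VT
\end{equation}
and $\dot H=(I+HN)(\dot\chi+\dot\chi NH+\chi\dot NH)$. Both follow from \eqref{eq:T}, the second because $(I-\chi N)^{-1}=I+HN$. The last assertion follows from the formulas above and the definition of $G$.
\end{proof}

\medskip
\textbf{Step 3: An approximate equation for $\Phi$.}
Write $F(A,h)=\log Z$. For a \emph{fixed} symmetric matrix $Q$, we have
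\begin{align}
-\partial_AF[Q]+\tfrac12\nabla F^\top Q\nabla F+\tfrac12\tr(Q\nabla^2F)&=0,\label{eq:pdeF}\\
-\partial_A\Phi[Q]+\tfrac12\nabla\Phi^\top Q\nabla\Phi+\tfrac12\tr(Q\nabla^2\Phi)&=\tfrac12e_Q,
\qquad e_Q:=\tr\big(Q(H-\chi)\big).\label{eq:pdePhi}
\end{align}
The first identity holds because $\partial_AF[Q]=\frac12\E X^\top QX$, and the second is \eqref{eq:env}. At the point $(A,h)$ we choose
\begin{equation}\label{eq:Q}
Q=A-ADA.
\end{equation}
Since $0\preceq ADA\preceq A^2\preceq(1-\delta)A$, and by \eqref{eq:G},
\begin{equation}\label{eq:Qprop}
\delta A\preceq Q\preceq A,\qquad (I+A\chi)Q(I+\chi A)=G,\qquad \chi Q\chi=DGD.
\end{equation}
Whenever we differentiate $e_Q$, the matrix $Q$ is held fixed, and \eqref{eq:Q} is substituted afterwards.

\begin{lemma}\label{lem:defect}
With the choice \eqref{eq:Q}, we have $|e_Q|\lesssim\Gamma_3$ and $|\dot e_Q|\lesssim\varepsilon\sqrt{\Gamma_4}$.
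\end{lemma}

\begin{proof}
Let $Y=\chi Q\chi$. Since $H-\chi=\chi N\chi+\chi NHN\chi$,
\[
e_Q=2\tr(MYMT)+\tr(YNHN).
\]
By \eqref{eq:small} the second term is $O(\Gamma_4)$. Since $T=S-SV^2T$, the first term is $2\tr(MYMS)+O(\Gamma_4)$. By \eqref{eq:Qprop} and \eqref{eq:G}, $|Y_{ij}|\le4|K_{ij}|$ for $i\ne j$. As $S$ has zero diagonal, $|\tr(MYMS)|\le4\Gamma_3$. This proves the first bound.

For the second, apply the product rule, noting that $\|\dot Y\|_{\HS}\lesssim\varepsilon$. Each resulting term is the trace of a product with one differentiated factor, all other factors being bounded. If the product also contains an undifferentiated $T$ or $N$, its trace is $O(\varepsilon\sqrt{\Gamma_4})$ by Lemma~\ref{lem:lip}, \eqref{eq:small} and the Cauchy--Schwarz inequality. The only term without such a factor is $2\tr(MYM\dot T)$. By \eqref{eq:Tdot} and $R=I-V^2T$, every term of $\dot T-\dot S$ does contain a factor $T$. It remains to note that
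\[
|\tr(MYM\dot S)|\le2\sum_{i\ne j}|Y_{ij}K_{ij}\dot K_{ij}|\le8\sqrt{\Gamma_4}\,\|\dot K\|_{\HS}.\qedhere
\]
\end{proof}

With $Q$ as in \eqref{eq:Q}, define
\[
\cL\varphi=-\partial_A\varphi[Q]+m^\top Q\nabla\varphi+\tfrac12\tr(Q\nabla^2\varphi).
\]
The operator acts entrywise on vectors and matrices.

\begin{lemma}\label{lem:drift}
We have $\cL m=\frac12\nabla e_Q$ and $|\nabla e_Q|\lesssim\sqrt{\Gamma_4}$. The matrix $\cR:=\cL\chi+\chi Q\chi$ satisfies $\|\cR\|_{\HS}\lesssim\sqrt{\Gamma_4}$, and
\begin{equation}\label{eq:LG}
\cL G=-G+A\cR A.
\end{equation}
\end{lemma}

\begin{proof}
Differentiate \eqref{eq:pdePhi} in a constant direction, with $Q$ fixed. This gives $\cL\dot\Phi=\frac12\dot e_Q$. Directions in $h$ yield $\cL m=\frac12\nabla e_Q$, and the bound on $\nabla e_Q$ is Lemma~\ref{lem:defect}. A direction $\dot A$ yields, by \eqref{eq:env},
\[
\cL\tr\big(\dot A(\chi+mm^\top)\big)=\partial_Ae_Q[\dot A].
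\]
On the other hand, $\cL(m^\top\dot Am)=(\dot Am)^\top\nabla e_Q+\tr(\dot AHQH)$. Subtracting,
\[
\tr\big(\dot A(\cL\chi+HQH)\big)=\partial_Ae_Q[\dot A]-(\dot Am)^\top\nabla e_Q.
\]
The right-hand side is $\dot e_Q$ for the velocity $(\dot A,-\dot Am)$, which has $b=0$ in \eqref{eq:eps}. Lemma~\ref{lem:defect} therefore gives $\|\cL\chi+HQH\|_{\HS}\lesssim\sqrt{\Gamma_4}$. By \eqref{eq:small} we may replace $HQH$ by $\chi Q\chi$.

Finally, $G=A+A\chi A$ gives
\[
\cL G=-Q-Q\chi A-A\chi Q+A(\cL\chi)A=-(I+A\chi)Q(I+\chi A)+A\cR A,
\]
and \eqref{eq:LG} follows from \eqref{eq:Qprop}.
\end{proof}

\medskip
\textbf{Step 4: Localization.}
Replacing $A$ by $A+\frac\delta2I$ and $\delta$ by $\delta/2$, we may assume $A\succ0$. Let $B_t$ be a standard Brownian motion in $\R^n$, and solve
\begin{equation}\label{eq:sde}
dA_t=-Q_t\,dt,\qquad dh_t=Q_tm_t\,dt+Q_t^{1/2}dB_t,\qquad(A_0,h_0)=(A,h).
\end{equation}
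A subscript $t$ means evaluation at $(A_t,h_t)$. The coefficients are smooth on $\{0\prec A\prec I\}\times\R^n$, and bounded for fixed $n$. Applying \eqref{eq:Qprop} to each quadratic form $\xi^\top A_t\xi$ gives
\begin{equation}\label{eq:At}
e^{-t}A\preceq A_t\preceq e^{-\delta t}A,\qquad\|Q_t\|\le e^{-\delta t}.
\end{equation}
So the solution exists for all time, $A_t$ satisfies \eqref{eq:spec}, and the generator is $\cL$. If $m_t$ in \eqref{eq:sde} were the true mean, the corresponding Ising measures would form a martingale. We write $\mathbf E$ for the expectation over $B$. All stochastic integrals below have integrands that are bounded for fixed $n$, so they have mean zero.

Let $g_p=\sum_{i\ne j}|G_{ij}|^p$. By \eqref{eq:G}, $\Gamma_p\le g_p\le4^p\Gamma_p$.

\begin{lemma}\label{lem:contract}
For $p\in\{3,4\}$, we have
\begin{equation}\label{eq:gradG}
\sum_{i\ne j}|\nabla G_{ij}|^p\lesssim g_p
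\end{equation}
and $\mathbf E\,\Gamma_{p,t}\lesssim e^{-pt}\,\Gamma_p$ for all $t\ge0$.
\end{lemma}

\begin{proof}
Let $U=G\circ G$, and let $U^\circ$ be its off-diagonal part. When $\dot A=0$, Lemma~\ref{lem:lip} gives $\dot G_{ij}=\sum_lG_{il}\dot D_lG_{lj}$ with $\sum_l\dot D_l^2\lesssim|\dot h|^2$. Hence, for $i\ne j$,
\[
|\nabla G_{ij}|^2\lesssim(U^2)_{ij}=(UU^\circ)_{ij}+U^\circ_{ij}U_{jj}.
\]
The matrix $U$ is symmetric and nonnegative, with row sums at most $\|G\|^2$. By the Schur test its norm on $\ell^{p/2}$ is $\lesssim1$. Applying this to each column of $U^\circ$ proves \eqref{eq:gradG}.

By \eqref{eq:LG} and H\"older's inequality,
\begin{align*}
\cL g_p&\le-pg_p+p\sum_{i\ne j}|G_{ij}|^{p-1}|(A\cR A)_{ij}|+\frac{p(p-1)}2\|Q\|\sum_{i\ne j}|G_{ij}|^{p-2}|\nabla G_{ij}|^2\\
&\le-pg_p+C\|A\|^2\sqrt{g_{2p-2}\,g_4}+C\|A\|g_p.
\end{align*}
The entries of $G$ are $\lesssim1$, and both $2p-2$ and $4$ are at least $p$. So $\sqrt{g_{2p-2}\,g_4}\lesssim g_p$. By It\^o's formula and \eqref{eq:At},
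\[
\frac d{dt}\mathbf E\,g_{p,t}\le(-p+Ce^{-\delta t})\,\mathbf E\,g_{p,t},
\]
and Gronwall's inequality completes the proof.
\end{proof}

\medskip
\textbf{Step 5: Comparison with the Ising model.}
Let $\Sigma=\nabla^2F=\Cov(X)$ and $\bar X=X-\E X$. For $w\in\R^n$, the derivative of $\Sigma$ in the field direction $w$ is $\kappa(w)=\E[(w^\top\bar X)\bar X\bar X^\top]$.

\begin{lemma}\label{lem:PI}
Under \eqref{eq:spec}, we have $\|\Sigma\|\le1/\delta$ and $\|\kappa(w)\|_{\HS}\lesssim|w|$. For symmetric $Y$, $\Var(\bar X^\top Y\bar X)\lesssim\|Y\|_{\HS}^2$.
\end{lemma}

\begin{proof}
The first bound is \eqref{eq:PI} for linear functions. Changing $X_i$ from $-1$ to $1$ changes $\bar X^\top Y\bar X$ by $4(Y\bar X)_i-4Y_{ii}X_i$. Since $\E|Y\bar X|^2\le\|Y\|_{\HS}^2/\delta$, the variance bound follows from \eqref{eq:PI}. Finally, $\tr(Y\kappa(w))=\Cov(w^\top X,\bar X^\top Y\bar X)\lesssim|w|\,\|Y\|_{\HS}$.
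\end{proof}

Put $\Delta=F-\Phi$ and $u=\nabla\Delta=\E X-m$. Differentiating \eqref{eq:pdeF} once and twice in $h$ gives
\[
\cL\nabla F=-\Sigma Qu,\qquad\cL\Sigma=-\Sigma Q\Sigma-\kappa(Qu).
\]
Together with \eqref{eq:pdeF}, \eqref{eq:pdePhi} and Lemma~\ref{lem:drift}, this yields
\begin{align}
\cL\Delta&=-\tfrac12e_Q-\tfrac12u^\top Qu,\label{eq:L1}\\
\cL u&=-\Sigma Qu-\tfrac12\nabla e_Q,\label{eq:L2}\\
\cL(\Sigma-\chi)&=-(\Sigma-\chi)Q\Sigma-\chi Q(\Sigma-\chi)-\kappa(Qu)-\cR.\label{eq:L3}
\end{align}
At $A=0$, the quantities $\Delta$, $u$ and $\Sigma-\chi$ vanish. Their derivatives in $A$ are bounded by a constant depending only on $n$ and $\delta$, by \eqref{eq:env}, Lemma~\ref{lem:lip} and the boundedness of the spins. By \eqref{eq:At}, all three therefore tend to $0$ along \eqref{eq:sde}, uniformly over trajectories.

\emph{The mean.} Let $f(t)=\mathbf E|u_t|^2$, which is at most $4n$. Since $\nabla u=\Sigma-H$, It\^o's formula and \eqref{eq:L2} give
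\[
f(t)+\int_t^\infty\mathbf E\|(\Sigma_s-H_s)Q_s^{1/2}\|_{\HS}^2\,ds
=\int_t^\infty\mathbf E\big[2u_s^\top\Sigma_sQ_su_s+u_s^\top(\nabla e_Q)_s\big]\,ds.
\]
Use $|u^\top\nabla e_Q|\le e^{-\delta s}|u|^2+e^{\delta s}|\nabla e_Q|^2$. By Lemmas~\ref{lem:drift}--\ref{lem:PI} and \eqref{eq:At}, the right-hand side is at most
\[
C\Gamma_4+C\int_t^\infty e^{-\delta s}f(s)\,ds.
\]
Gronwall's inequality, applied backward in time, gives
\begin{equation}\label{eq:back}
\sup_{t\ge0}\mathbf E|u_t|^2+\int_0^\infty\mathbf E\|(\Sigma_t-H_t)Q_t^{1/2}\|_{\HS}^2\,dt\lesssim\Gamma_4.
\end{equation}
Taking $t=0$ proves \eqref{eq:main2}.

\emph{The free energy.} By \eqref{eq:L1},
\[
\log Z-\Phi=\frac12\int_0^\infty\mathbf E\big[(e_Q)_t+u_t^\top Q_tu_t\big]\,dt.
\]
By Lemmas~\ref{lem:defect} and \ref{lem:contract} and by \eqref{eq:back}, the absolute value of the integrand is $\lesssim e^{-3t}\Gamma_3+e^{-\delta t}\Gamma_4$. This proves \eqref{eq:main1}.

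\emph{The covariance.} By \eqref{eq:L3}, Lemmas~\ref{lem:drift} and \ref{lem:PI}, and \eqref{eq:small},
\[
\|\Sigma-\chi\|_{\HS}\lesssim\int_0^\infty\mathbf E\Big[e^{-\delta t/2}\|(\Sigma_t-H_t)Q_t^{1/2}\|_{\HS}+e^{-\delta t}|u_t|+\sqrt{\Gamma_{4,t}}\Big]\,dt.
\]
By the Cauchy--Schwarz inequality, \eqref{eq:back} and Lemma~\ref{lem:contract}, this is $\lesssim\sqrt{\Gamma_4}$. This proves \eqref{eq:main3} and completes the proof of Theorem~\ref{thm:main}. \qed

\section{Proof of Corollary \ref{cor:clt}}

Keep $A$ fixed and regard all quantities as functions of $\tau$ through the field $h+\tau\theta$. By \eqref{eq:gradG} and H\"older's inequality, $|\dot g_4|\lesssim g_4$. Hence
\begin{equation}\label{eq:tilt}
\Gamma_4(\tau)\lesssim e^{C|\tau|}\Gamma_4(0).
\end{equation}
Let $w=\chi\theta$. By Lemma~\ref{lem:lip} and \eqref{eq:small},
\[
|\dot m-w|+|\dot\omega|\lesssim\sqrt{\Gamma_4},
\qquad\text{hence}\qquad
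\|\dot D\|\lesssim\|\dot m\|_\infty+\|\dot\omega\|_\infty\lesssim\|w\|_\infty+\sqrt{\Gamma_4}.
\]
Since $\dot\chi=(I-DA)^{-1}\dot D(I-AD)^{-1}$, we obtain $|\dot w|\lesssim\|w\|_\infty+\sqrt{\Gamma_4}$. Put $\zeta=\|w(0)\|_\infty+\sqrt{\Gamma_4(0)}$. By \eqref{eq:tilt} and Gronwall's inequality, $|w(\tau)-w(0)|\lesssim e^{C|\tau|}\zeta$. Integrating $\dot m$ gives
\[
|m(\tau)-m(0)-\tau w(0)|\lesssim e^{C|\tau|}\zeta.
\]
By \eqref{eq:main2} and \eqref{eq:tilt}, the same bound holds with $m(\tau)$ replaced by $\nabla F(A,h+\tau\theta)$. Now \eqref{eq:mgf} follows from
\[
\log\E e^{\tau\theta^\top X}=\int_0^\tau\theta^\top\nabla F(A,h+s\theta)\,ds.
\]

For the limit theorem, note that $\theta^\top\chi\theta\in[0,1/\delta]$, and pass to a subsequence along which it tends to some $\sigma^2$. If $\zeta\to0$, the moment generating function of $\theta^\top(X-m)$ converges on $\R$ to that of $N(0,\sigma^2)$. This implies convergence in distribution and of second moments, hence convergence in the $2$-Wasserstein distance.

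It remains to prove \eqref{eq:apriori}. Write $\chi^{-1}=\Lambda'-A^\circ$ with $\Lambda'$ diagonal. Then $\Lambda_i'v_i=(\chi^{-1})_{ii}\chi_{ii}\ge1$, and
\[
\chi=\Lambda'^{-1}+\Lambda'^{-1}(A^\circ+A^\circ\chi A^\circ)\Lambda'^{-1}.
\]
So $|K_{ij}|\le|A_{ij}|+|(A^\circ\chi A^\circ)_{ij}|$ for $i\ne j$. The entries of $A^\circ\chi A^\circ$ are at most $\alpha/\delta$ in absolute value, and the sum of their squares is at most $\delta^{-2}\tr(A^\circ)^4$. This gives the first inequality. The second holds because $\sum_{i\ne j}A_{ij}^4\le n\alpha^2$ and $\tr(A^\circ)^4\le n$. \qed

\section{Proof of Corollary \ref{cor:haar}}

For a diagonal matrix $0\preceq D\preceq I$, let $G_D=A(I-DA)^{-1}$. For a matrix $W$, put $[W]=(\sum_{i\ne j}W_{ij}^4)^{1/4}$, a seminorm dominated by $\|W\|_{\HS}$. We show that, with probability at least $1-e^{-n}$,
\begin{equation}\label{eq:unif}
\sup_D\,[G_D]\lesssim\eta.
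\end{equation}
By \eqref{eq:G}, this gives $\Gamma_4\lesssim\eta^4$ for all $h$. Since $\Gamma_2\le\|G\|_{\HS}^2\lesssim n\eta^2$, it also gives $\Gamma_3\le\sqrt{\Gamma_2\Gamma_4}\lesssim\eta^3\sqrt n$. The corollary then follows from Theorem~\ref{thm:main}.

Changing the sign of a row of $O$ does not change $A$, so we may take $O$ to be Haar distributed on $SO(n)$. We use concentration on this group \cite[Theorem~5.17]{Mec}: a function that is $L$-Lipschitz in the Hilbert--Schmidt metric differs from its mean by more than $t$ with probability at most $C_0e^{-c_0nt^2/L^2}$, where $C_0,c_0>0$ are universal.

For $r\ge0$, let $D^{(r)}$ be obtained by rounding the entries of $D$ down to multiples of $2^{-r}$. Put
\[
W_0=G_{D^{(0)}},\qquad W_r=G_{D^{(r)}}-G_{D^{(r-1)}}\quad(r\ge1),
\]
so that $G_D=\sum_{r\ge0}W_r$. The derivative of $G_D$ in $A$ is $(I-AD)^{-1}\dot A(I-DA)^{-1}$, and $\|\dot A\|_{\HS}\le2\eta\|\dot O\|_{\HS}$. Since $\|D^{(r)}-D^{(r-1)}\|\le2^{-r}$, the map $O\mapsto W_r$ is Lipschitz with constant $L_r=C\eta2^{-r}$.

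Conjugation by a diagonal sign matrix preserves the law of $A$ and commutes with every $D$. So the off-diagonal entries of $W_r$ have mean zero. By concentration their fourth moments are $\lesssim L_r^4/n^2$, and therefore $[W_r]$ has mean $\lesssim L_r$. Applying concentration to $[W_r]$ itself,
\[
P\big([W_r]>CL_r\sqrt{r+1}\big)\le e^{-4n(r+1)}
\]
for $C$ large enough. The matrix $D^{(r)}$ determines $D^{(r-1)}$ and takes at most $(2^r+1)^n\le e^{n(r+1)}$ values. A union bound over these values and over $r$ shows that, with probability at least $1-e^{-n}$, we have $[W_r]\lesssim\eta2^{-r}\sqrt{r+1}$ for all $D$ and all $r$. Summing over $r$ proves \eqref{eq:unif}. \qed

\section{Proof of Corollary \ref{cor:orth}}

Constants in this section depend on $\beta$ and $L$, and we may assume that $n$ is large. Since $\lambda^2-\beta^2=\lambda$ and $J^2=I$,
\[
\chi_1:=(\lambda I-\beta J)^{-1}=I+\frac\beta\lambda J.
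\]
Let $\chi_0$ be $\chi_1$ with its diagonal entries replaced by $1$, and put $A'=\lambda I-\chi_0^{-1}$. Then $\chi_0-\chi_1$ and $A'-\beta J$ both have operator norm $O(n^{-1/2})$, and hence Hilbert--Schmidt norm $O(1)$. As $2\beta<1$, every matrix on the segment from $\beta J$ to $A'$ satisfies \eqref{eq:spec} after a scalar shift, with $\delta$ depending only on $\beta$.

By construction, $(m,\Lambda)=(0,\lambda I)$ solves \eqref{eq:TAP} for $(A',0)$, with $\chi=\chi_0$ and $K_{ij}=\beta J_{ij}/\lambda$. So $\Gamma_3=O(\sqrt n)$ and $\Gamma_4=O(1)$. Theorem~\ref{thm:main} gives
\[
F(A',0)=n\log2+\frac n2(\lambda-1)+\frac12\log\det\chi_0+O(\sqrt n),
\qquad\|\Sigma(A',0)-\chi_0\|_{\HS}=O(1).
\]
The eigenvalues $\pm1$ of $J$ have multiplicities $(n\pm\tr J)/2$, and $\tr J=O(\sqrt n)$. Therefore
\[
\log\det\chi_0=\log\det\chi_1+O(\sqrt n)=\frac n2\log\Big(1-\frac{\beta^2}{\lambda^2}\Big)+O(\sqrt n)=-\frac n2\log\lambda+O(\sqrt n).
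\]

It remains to pass from $A'$ to $\beta J$. For the free energy, $|F(A',0)-F(\beta J,0)|\le\frac n2\|A'-\beta J\|=O(\sqrt n)$. For the covariance, $\E X=0$ at zero field, so Lemma~\ref{lem:PI} gives, for symmetric $Y$,
\[
|\partial_A\tr(Y\Sigma)[\dot A]|=\tfrac12|\Cov(X^\top YX,X^\top\dot AX)|\le C\|Y\|_{\HS}\|\dot A\|_{\HS}.
\]
Integrating along the segment gives $\|\Sigma(A',0)-\Sigma(\beta J,0)\|_{\HS}=O(1)$, which completes the proof. \qed

\end{document}
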